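\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Th}{Th}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\an}{^{\rm an}}
\newcommand{\sym}{^{\rm sym}}
\newcommand{\vir}{^{\rm vir}}
\newcommand{\dbar}{\bar\partial}

\title{Comparison of the complex analytic and the symplectic Gromov--Witten invariants of K\"ahler orbifolds,\\ in homology and in $K$-theory}
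\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold or orbifold, and let $M=\overline{\mathcal M}_{g,n}(X,A)$ be its moduli stack of stable maps. The GW-invariants of $X$ are the pairings of cohomology classes on $M$ with a virtual class in $H_{2d}(M;\QQ)$, where $d$ is the expected dimension. Their counterparts in $K$-theory are the numbers $\chi(M,\cO\vir\otimes V)$. Here $V$ is a vector bundle on $M$, typically a product of cotangent lines and of bundles pulled back by the evaluation maps.

These invariants have two constructions. The first treats $M$ as a complex space and uses the normal cone of its obstruction theory. It is due to Li--Tian and Behrend--Fantechi \cite{LT1,BF} for projective manifolds, to Abramovich--Graber--Vistoli \cite{AGV} for projective orbifolds, and to Givental and Y.-P.~Lee \cite{Gi,YL} in $K$-theory. We call it the \emph{analytic} construction, meaning complex analytic, and we formulate it below without assuming that $X$ is algebraic. The second, or \emph{symplectic}, construction perturbs the Cauchy--Riemann equation. It was carried out in \cite{LT2,FO} for manifolds and in \cite{CR} for orbifolds, and it was recast in terms of global charts in \cite{AMS,HS}. Its $K$-theoretic version is due to Abouzaid--McLean--Smith \cite{AMS}.

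Li and Tian \cite{LT3}, and independently Siebert \cite{Si}, proved that the two virtual classes agree when $X$ is a projective manifold. Both proofs use an ample line bundle to write the obstruction sheaf as a quotient of a holomorphic vector bundle. Both then identify two cones by a local comparison of top-dimensional cycles. A K\"ahler manifold need not even deform to a projective one \cite{Vo}, and a class in $K$-theory is not determined locally. The purpose of this paper is to remove both restrictions.

\begin{theo}\label{A}
Let $X$ be any compact K\"ahler orbifold. Then for all $g$, $n$ and $A$,
$$[M]\an=[M]\sym\in H_{2d}(M;\QQ).$$
The same equality holds for the inertia stack $IM$.
\end{theo}

\begin{theo}\label{B}
In the same situation, for every holomorphic vector bundle $V$ on $M$, the number $\chi(M,\cO\vir\otimes V)$ equals the symplectic $K$-theoretic invariant $\chi\sym(M,V)$.
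\end{theo}

Thus the quantum $K$-invariants of a compact K\"ahler manifold, with vector bundles as insertions, are symplectic deformation invariants. In the other direction, its symplectic GW-classes are Hodge classes, by formula \eqref{an} below. The K\"ahler form serves only to make $M$ compact and to provide the symplectic charts. The proofs apply to any complex orbifold for which these are available.

The method also compares the classes localized by a two-form. Let $\theta$ be a closed holomorphic two-form with $\theta(A)=0$. Let $M_\theta\subset M$ consist of the maps $u$ for which the image of $du$ lies in the kernel of $\theta$. J.~Lee and Parker \cite{Le,LP} use $\theta$ to deform the complex structure to almost complex structures $J_\epsilon$ whose moduli space is $M_\theta$. Kiem and Li \cite{KL} obtain a class on $M_\theta$ from a cosection of the obstruction sheaf.

\begin{theo}\label{C}
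Let $X$ be a K\"ahler manifold, possibly non-compact, and assume that $M_\theta$ is compact. For small $\epsilon>0$, the symplectic virtual class for $J_\epsilon$ equals the cosection localized analytic class in $H_{2d}(M_\theta;\QQ)$.
\end{theo}

This applies in particular to the local invariants of spin curves. We do not treat torsion refinements of the virtual class, or insertions in $K$-theory other than vector bundles.

We outline the proofs. Locally $M$ is the zero space of a holomorphic map $\phi\colon R\to W$, which we obtain by matching holomorphic maps on two pieces of the domain curve. We show that each symplectic chart maps to such a holomorphic chart with degree one. This map need only be continuous, so no smoothness in the gluing parameters is required. It is enough to identify the limit of the dilated graphs of the obstruction section with the normal cone, and Theorems \ref{A} and \ref{C} follow. The limit cone is the idea of \cite{LT3,Si}, and Banach spaces of maps from bordered curves appear in \cite{Si}. We avoid a global holomorphic bundle by working with cycles in the obstruction sheaf, as in \cite{CL,KL}. Topological descriptions of cosection localization are given in the appendix of \cite{KL} and in \cite{Sa}.

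For Theorem \ref{B} we prove an index theorem for $\cO\vir$ on a compact analytic stack. In the algebraic case, with global embeddings and resolutions, it is the virtual Riemann--Roch theorem of \cite{FG,To}. Our proof uses neither. We blow up each chart along the worst singularities of $M$ and divide $\phi$ by a power of the exceptional divisor. The Euler characteristic and the index change by the same amount, and by weighted principalization \cite{ATW,McQ} finitely many such steps make $M$ empty. Computing virtual classes by successive blow-ups is an idea of Y.~Zhao \cite{Zh}, who used ordinary blow-ups of derived schemes. The passage from an obstruction theory to a smooth global chart goes back to Joyce \cite{Jo}.

Section 2 recalls the symplectic construction. Section 3 builds the holomorphic charts and compares them with the symplectic ones. Theorems \ref{A} and \ref{C} are proved in Section 4, and Theorem \ref{B} in Section 5.

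\section{Symplectic construction of the invariants}

In this section we isolate the properties of the symplectic construction that will be used.

Orbifolds and Deligne--Mumford stacks are separated and second countable, and need not be effective. We write $H_*$ for rational Borel--Moore homology of the coarse space, and count a cycle on the uniformizer of $[U/\Gamma]$ with weight $1/|\Gamma|$. We often use the following standard fact.

\begin{itemize}
\item[$(*)$] Suppose a space is locally a finite union of closed subsets, each homeomorphic to a manifold or a complex analytic set of real dimension at most $m$. Then $H_j$ vanishes on its open subsets for $j>m$, and so $H_m$ is a sheaf.
\end{itemize}

For an orbifold $X$, stable maps are twisted stable maps, with the same convention for the gerbes at the markings in both theories. The dimension $d$ is locally constant. Let $\mathfrak M$ be the smooth stack of twisted prestable curves \cite{Ol}. The tangent complex $\TT$ of $M$ lies in a triangle $R\pi_*u^*T_X\to\TT\to T_{\mathfrak M}$. The obstruction sheaf $\Ob=H^1(\TT)$ is the quotient of $R^1\pi_*u^*T_X$ by the deformations of the domain.

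Let $x=(C_0,u_0)\in M$ have $k$ nodes. Let $\Def^0_x$ be the space of first order deformations of $x$ that keep all nodes. Let $\Ob^0_x$ be the quotient of $H^1(u_0^*T_X)$ by the deformations of $C_0$ that keep all nodes. Near a node, the nearby curves are uniformized by $\{zw=t\}$, where $t$ is the smoothing parameter. Near a marked point we use a uniformizing coordinate $z$ and put $w=0$.

\begin{defi}\label{CR}
A Cauchy--Riemann chart consists of a topological orbifold $U$, a real vector bundle $E$ with a continuous section $s$, a continuous family of twisted curves $C_y$ with maps $u_y\colon C_y\to X$ for $y\in U$, and linear maps $\lambda_y$ from $E_y$ to the $u_y^*T_X$-valued $(0,1)$-forms on $C_y$. Near each zero $x$ of $s$ we require the following, on a uniformizer and equivariantly for $\Gamma=\Aut(x)$.
\begin{enumerate}
\item[(a)] $\dbar u_y=\lambda_y(s(y))$, and the family identifies $s^{-1}(0)$ with a local uniformizer of $M$.
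\item[(b)] The map $u$ is continuous on the total space. Away from nodes and markings, $u_y$ is continuous in $y$ in $C^1_{\rm loc}$, and $\lambda_y$ in $C^0_{\rm loc}$. Near them, $|\lambda_y|\le c(|z|+|w|)^\delta$ in the metric $|dz/z|$, for some $c,\delta>0$.
\item[(c)] $U=U_0\times\Delta^k$, where $\Gamma$ acts on the polydisc $\Delta^k$ as on the smoothing parameters. The $j$-th smoothing parameter of $C_y$ is the $j$-th coordinate times a nowhere zero continuous function. The stratum $U_0$ is a $C^1$ manifold along which $s$, $C_y$ and $u_y$ are of class $C^1$.
\item[(d)] For $ds_x\colon T_xU_0\to E_x$, the family induces $\ker ds_x\cong\Def^0_x$, and $\lambda_x$ induces $\coker ds_x\cong\Ob_x^0$.
\end{enumerate}
\end{defi}

These conditions restate the gluing theorems of the symplectic theory, which we take as given. In \cite{FO,CR}, $U$ is the space of solutions of $\dbar u\in E_u$, the map $\lambda$ is the inclusion, the forms vanish near nodes and markings, and (c) is the gluing map. In \cite{AMS,HS}, $U$ is the quotient of the thickened moduli space by a compact group. That space is a fibrewise smooth topological submersion over a manifold of curves in projective space, on which the smoothing parameters are part of a coordinate system. This gives (c). There $\lambda$ is zero on the summands of $E$ that fix the framing, and satisfies (b) with $\delta=1$. In every case $U_0$ is cut out transversally, and linearizing the equation gives (d).

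A form bounded as in (b) has continuous local $\dbar$-primitives, which are written down in the proof of Proposition \ref{degree}. It therefore has a class in $H^1(u_y^*T_X)$. This explains (d), and gives maps $\rho\colon E_y\to\Ob_y$ for $y\in M$. The complex structures of $\Def^0_x$, $\Ob^0_x$ and $\Delta^k$ orient $TU-E$. We call oriented data $(U,E,s,\rho)$ of this kind, with or without a family of maps, a \emph{topological chart}. The fixed loci $(U^\gamma,E^\gamma,s,\rho)$ for $\gamma\in\Gamma$, oriented in the same way, are topological charts of $IM$ with the sheaf $\Ob^\gamma$.

The next notion covers both ways of passing from charts to a class. It is a form of the weighted branched manifolds of \cite{Mc}.

\begin{defi}
A thickening of $M$ is a locally compact orbispace $T$ with an oriented bundle $E$ of even rank and a section $s$ whose zero set is $M$. Locally a uniformizer of $T$ is the union of a finite list of closed subsets $U_b$, called branches, each a topological chart $(U_b,E,s,\rho_b)$. The formal average of the germs of the $(U_b,\rho_b)$ must be independent of the local description.
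\end{defi}

By $(*)$ the averages of the classes $[U_b]$ glue to a class $[T]$. With $\Th(E)$ the Thom class, put
$$[M]\sym=s^*\Th(E)\cap[T]\in H_{2d}(M).$$
A global chart is a thickening with one branch, after we stabilize by $E$ if necessary. In that case this is the definition of \cite{AMS,HS}. The definition of \cite{FO,CR} uses multisections on a good coordinate system, for which we refer to \cite{FOOO}.

\begin{lemm}\label{good}
Let $M$ be compact, with a good coordinate system of smooth charts whose coordinate changes commute with $\rho$. Its virtual class is that of a thickening with branches of the form
$$U^\Lambda=\{(y,v)\in U\times P: s(y)=\Lambda_yv\},$$
with bundle $P$, section $v$ and map $\rho\Lambda$. Here $U$ is one of the charts, $P$ is a vector space, and $\Lambda\colon P\to E$ is a smooth map which along $M$ surjects onto $\coker ds$ and onto $\Ob$.
\end{lemm}

\begin{proof}
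Choose compact sets $K_i\subset\operatorname{Int}K_i'\subset K_i'\subset U_i$ such that the interiors of the $K_i$ cover $M$. Near $x\in M$, the charts with $x\in K_i'$ form a flag of submanifolds carrying a flag of subbundles. Extend a frame of the smallest bundle successively to sections over the larger charts, cut it off near $x$, and take its $\Gamma$-translates. This gives compatible multivalued linear maps from a vector space to the bundles $E_i|_{K_i'}$. Each branch has the two surjectivity properties near $x$, because coordinate changes identify the cokernels of $ds$. Let $\Lambda$ be a direct sum of finitely many such maps, so that these properties hold along all of $M$ and $\dim P$ is even.

Let $T$ consist of the pairs $(y,v)$, with $y\in\bigcup K_i$ and $v$ small, such that $s(y)=\Lambda_yv$ for some branch. For a fixed branch, the sets $U_i^\Lambda$ with $x\in K_i$ are nested manifolds of the same dimension near $(x,0)$. So they coincide there. Since $x$ is interior to some $K_i$, the space $T$ is a thickening. For a small regular value $v$, the multisection $s-\Lambda v$ is compatible and transversal. Its weighted zero set is the fibre of $T\to P$ over $v$, which represents $v^*\Th(P)\cap[T]$.
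\end{proof}

The same construction works near a compact subset of a non-compact $M$. Applying either definition to the fixed loci gives $[IM]\sym$.

We turn to $K$-theory, with $M$ compact. By \cite{Pa}, $M$ carries a topological complex vector bundle whose fibres are multiples of the regular representations of the isotropy groups. Using partitions of unity, $\TT$ tensored with the continuous functions is then represented by a bounded complex of vector bundles. It thus has a class $\mathfrak t\in K^0(M)$, the sum of the index bundle of $\dbar$ on $u^*T_X$ and the class of $T_{\mathfrak M}$.

For a line bundle on $IM$ with first Chern class $c$, on which the automorphism acts by $\zeta$, put $\operatorname{Ch}=\zeta e^c$. Put $\operatorname{Td}=c/(1-e^{-c})$ if $\zeta=1$, and $\operatorname{Td}=(1-\zeta^{-1}e^{-c})^{-1}$ otherwise. Extend $\operatorname{Ch}$ additively and $\operatorname{Td}$ multiplicatively, and define
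\begin{equation}\label{chisym}
\chi\sym(M,V)=\int_{[IM]\sym}\operatorname{Ch}(V)\operatorname{Td}(\mathfrak t).
\end{equation}
In \cite{AMS} the invariant is defined on a smoothed global chart, as the orbifold index of the Thom class of $E$ twisted by $V$. The stable complex structure on $TT-E$ comes from the linearized equation and has class $\mathfrak t$. Kawasaki's theorem \cite{Ka2} evaluates this index as \eqref{chisym}. We use the formula because it also makes sense for the charts of \cite{CR}.

\section{Holomorphic charts}

Our aim in this section is to present $M$ locally by holomorphic equations, and to map the symplectic charts to these presentations. For the moment let $M$ be any analytic Deligne--Mumford stack with a coherent sheaf $\Ob$.

\begin{defi}
A holomorphic chart $(R,W,\phi)$ is a holomorphic map $\phi$ from a complex manifold $R$ to a vector space $W$, with an \'etale map $Z=\phi^{-1}(0)\to M$ and an isomorphism $\coker(d\phi|_Z)\cong\Ob|_Z$. A morphism to $(R',W',\phi')$ is a pair of holomorphic maps $\Phi\colon R\to R'$ and $a\colon R\to\operatorname{Hom}(W,W')$ such that $\phi'\circ\Phi=a\phi$, the map $\Phi|_Z$ lies over $M$, and $a$ induces the identity of $\Ob$. An atlas is a family of charts covering $M$ such that every germ of an isomorphism $Z\to Z'$ over $M$ extends to a morphism.
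\end{defi}

We write $I$ for the ideal of $Z$, and $d=\dim R-\dim W$. A \emph{stabilization} is a chart $(R\times N,W\oplus N,\phi\oplus\mathrm{id})$. By the implicit function theorem, every chart is near $x$ a stabilization of one with $d\phi(x)=0$. Atlases are taken to be closed under restriction, isomorphism, and adding or removing such factors.

\begin{lemm}\label{iso}
(1) If $\dim R=\dim R'$, the morphism can locally be chosen invertible.

(2) Suppose each $x$ has an $\Aut(x)$-equivariant chart. Then the fixed charts $(R^\gamma,W^\gamma,\phi)$ form an atlas of $IM$ with the sheaf $\Ob^\gamma$.
\end{lemm}

\begin{proof}
Regard $R'$ as an open subset of a vector space. For a linear map $L$ from $W$ to this space, the pair
\begin{equation}\label{modify}
\Phi+L\phi,\qquad a+\int_0^1d\phi'(\Phi+cL\phi)\,L\,dc
\end{equation}
is again a morphism. At a given point, $(d\Phi,a)$ is a quasi-isomorphism between complexes of vector spaces with the same ranks. Some homotopy $L$ therefore makes it an isomorphism. This proves (1).

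For (2), linearize the actions and write $\Phi|_{R^\gamma}=(\Phi_0,\Phi_1)$ for its fixed and moving parts. Then $\Phi_1$ lies in the ideal $I_\gamma$ of $Z^\gamma$. The fixed part of $\phi'$ has no term linear in the moving variables. Hence $\phi'\circ\Phi_0$ is congruent modulo $I_\gamma^2$ to the fixed part of $a\phi$. We absorb the error into $a$.
\end{proof}

We return to stable maps.

\begin{prop}\label{atlas}
For any complex orbifold $X$, the pair $(M,\Ob)$ has a canonical atlas, with an equivariant chart at each point, in which $d\phi|_Z$ represents $\TT$. If $X$ is algebraic, the local presentations of the usual perfect obstruction theory are charts of this atlas.
\end{prop}

\begin{proof}
Fix $x=(C_0,u_0)$. All choices below are made $\Gamma$-equivariantly, by taking orbits of points and averaging linear data.

\emph{The curves.} Take small disjoint neighbourhoods of the nodes, of the markings, and of finitely many further points, at least one on each component. Put $A_t=\{zw=t,\ |z|,|w|\le1\}$. Replace the neighbourhood of a node by $[A_t/\mu_r]$, and leave that of a marking unchanged. Replace that of a further point by the disc $A_t/(z\leftrightarrow w)$, which has the coordinate $z+w$. Each node and each further point has its own parameter $t$.

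The last operation is a Schiffer variation. Its Kodaira--Spencer class evaluates quadratic differentials at the point. With enough points, and after restricting the Schiffer parameters to a linear subspace, we obtain a miniversal family $\cC\to S=\Delta^k\times S'$. Let $\Sigma_2$ be the union of the pieces just described, and let $\Sigma_1$ be the complement of the regions $|z|,|w|<1/2$. Both $\Sigma_1$ and the union of collars $\Sigma_{12}=\Sigma_1\cap\Sigma_2$ are independent of $t\in S$.

\emph{The maps.} Extend $u_0$ smoothly to $\cC$. The exponential map is \'etale from a disc bundle $\tilde X$ in the pullback of $T_X$ to $\cC\times X$, and we pull back the complex structure. Then $\tilde X\to\cC$ is a representable holomorphic submersion, and its germ along the graph of $u_0$ is canonical. Maps close to $u_0$ are sections of it over the fibres $C_t$.

Over $\Sigma_2$, uniformizing charts of $X$ give linear fibre coordinates on $\tilde X$. Over a neighbourhood of $\Sigma_1$, the graph is an open Riemann surface, so it has a Stein neighbourhood \cite{Siu}. By Cartan's Theorem B, the pullback of $u_0^*T_X$ to this neighbourhood has a section which vanishes on the graph and whose vertical derivative there is the identity. This section gives linear fibre coordinates over $\Sigma_1\times S$. Let $g_t$ be the change from the second coordinates to the first over $\Sigma_{12}$.

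Let $B_1$, $B_2$ and $H_{12}$ be the Banach spaces of continuous sections over $\Sigma_1$, $\Sigma_2$ and $\Sigma_{12}$ that are holomorphic in the interior. The space $B_2$ does not depend on $t$, because a holomorphic function on $A_t$ is uniquely $c+f_1(z)+f_2(w)$ with $f_i(0)=0$. By stability, the Lie algebra $\mathfrak a$ of $\Aut(C_0)$ embeds in $B_1$. Choose a linear projection $\mathrm{sl}\colon B_1\to\mathfrak a$ that depends only on the values at finitely many interior points. With $B=B_1\oplus B_2$ and $H=H_{12}\oplus\mathfrak a$, define near the base point the holomorphic map
$$F\colon S\times B\to H,\qquad F(t,b_1,b_2)=\bigl(b_1-g_t(b_2),\ \mathrm{sl}(b_1)\bigr).$$

The first component of $F$ cuts out the Douady space of holomorphic maps from the fibres of $\cC$. This space is smooth over $M$, with relative tangent space $\mathfrak a$ at $x$. Hence $F^{-1}(0)$ is \'etale over $M$. Along it, $B\to H_{12}$ is the \v Cech complex of $u^*T_X$. The boundary conditions do not affect the cohomology, since each boundary circle of one piece is interior to the other. So $dF$ is Fredholm and represents $\TT$.

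\emph{Reduction to finite dimensions.} At the base point, $dF|_{S'\times B}$ has kernel $\Def_x^0$ and cokernel $\Ob_x^0$. Write $H=W\oplus H'$, where $H'$ is its image. The smoothing parameters, a linear projection to $\Def^0_x$, and the $H'$-component of $F$ are coordinates $(r,h)\in R\times H'$ on $S\times B$, with $R\subset\Delta^k\times\Def_x^0$. In these coordinates
\begin{equation}\label{normal}
F(r,h)=\bigl(\phi(r)+G(r,h)h,\ h\bigr),
\end{equation}
where $\phi$ and $G$ are holomorphic and $G$ vanishes at the base point. Thus $(R,W,\phi)$ is a chart.

\emph{Morphisms.} Take two such charts and a local isomorphism $Z\to Z'$ over $M$. Extend it to $\Phi\colon R\to R'$, and choose $a$ inducing the identity of $\Ob$. Over the subspace of $R$ defined by $I^2$, each chart supplies an extension of the family of curves on $Z$, and extensions of the map on two pieces. The resulting \v Cech cocycles are $\phi$ and $\phi'\circ\Phi$. Both represent the obstruction to extending the stable map, which lies in $\Ob\otimes I/I^2$. Hence
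$$\phi'\circ\Phi-a\phi\equiv d\phi'(\xi)\pmod{I^2}$$
for some vector $\xi$ with entries in $I$. Replace $\Phi$ by $\Phi-\xi$ and absorb the remaining error into $a$. This gives a morphism.

Finally, a perfect obstruction theory is locally that of a chart. For stable maps to an algebraic target its obstruction classes are the same \v Cech classes \cite{LT1,BF,AGV}. So the last argument applies to those charts too.
\end{proof}

\begin{defi}\label{one}
A topological chart $(U,E,s,\rho)$ has degree one if near each zero $x$ there are a holomorphic chart $(R,W,\phi)$, a real vector space $N$, a continuous map $r\colon U\to R$ and a trivialization $(\alpha,\beta)\colon E\to W\oplus N$ with the following properties. We have $\alpha s=\phi\circ r$. On the zero set, $r$ is the identity of $M$ and $\alpha$ lifts $\rho$. The map $\Psi=(r,\beta s)\colon U\to R\times N$ has local degree one at $x$.
\end{defi}

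The degree is defined because $x$ is the only preimage of $\Psi(x)$ and $TU-E$ is oriented.

\begin{prop}\label{degree}
A Cauchy--Riemann chart has degree one. So do its fixed loci, as charts of $IM$.
\end{prop}

\begin{proof}
We keep the notation of the previous proof and again work equivariantly. The ways of identifying $C_y$ with a fibre of $\cC$, close to the given way at $x$, form a bundle over $U$ with fibre dimension $\dim\mathfrak a$. By (b) and the implicit function theorem, exactly one of them satisfies $\mathrm{sl}(u_y)=0$. It is continuous in $y$ and of class $C^1$ along $U_0$. We obtain $t(y)\in S$, and expressions $u_{y,1}$ and $u_{y,2}$ for $u_y$ in the two fibre coordinates.

We need right inverses $T_1$ and $T_2$ of $\dbar$ on the two pieces. Fix $p>2$ with $p(1-\delta)<2$. As $\Sigma_1$ has no closed component, a Cauchy kernel gives $T_1\colon L^p\to W^{1,p}$. On $A_t$, write a form as $f_1\,d\bar z$ where $|z|\ge|w|$, and as $f_2\,d\bar w$ elsewhere. Extend $f_1$ and $f_2$ by zero to the unit disc, and let $T_2$ be the sum of their Cauchy transforms in $z$ and in $w$. At a marking only $z$ occurs.

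For the form $\lambda_yv$, condition (b) gives $|f_1|\le c'|v||z|^{\delta-1}$, and likewise for $f_2$. By dominated convergence, $f_1$ and $f_2$ vary continuously in $L^p$. So $T_2\lambda_yv$ is a continuous primitive, and its restriction to $\Sigma_{12}$ varies continuously in $W^{1,p}$. By (a),
$$b_i(y)=u_{y,i}-T_i\lambda_ys(y)$$
is holomorphic. Since $b_2$ is read off from Laurent expansions on the collars, $b\colon U\to B$ is continuous.

Put $m_y=\int_0^1dg_{t(y)}\bigl(u_{y,2}-cT_2\lambda_ys(y)\bigr)\,dc$. Let $\Pi$ be a bounded projection from the $W^{1,p}$ sections over $\Sigma_{12}$ to the holomorphic ones. From $u_{y,1}=g_{t(y)}(u_{y,2})$ we get $F(t(y),b(y))=\mu_y(s(y))$, where
$$\mu_y(v)=\Bigl(\Pi\bigl(m_yT_2\lambda_yv-T_1\lambda_yv\bigr),\ -\mathrm{sl}(T_1\lambda_yv)\Bigr).$$
The map $\mu\colon E\to H$ is continuous and fibrewise linear. At a zero $y$ of $s$, the first component of $\mu_y(v)$ is a difference of local primitives of $\lambda_yv$. Its class in $\Ob_y$ is therefore $\rho(v)$.

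Let $(r(y),h(y))$ be the coordinates of $(t(y),b(y))$, and put
$$\alpha_y=\bigl(\mathrm{pr}_W-G(r(y),h(y))\,\mathrm{pr}_{H'}\bigr)\mu_y.$$
By \eqref{normal}, $\alpha s=\phi\circ r$. On the zero set, $r$ is the identity of $M$. There $\alpha$ lifts $\rho$, since $\mu-\alpha$ takes values in the image of $dF$. By (d), $\alpha_x$ is onto, with kernel $N=ds(T_xU_0)$. Extend a projection $E_x\to N$ to $\beta\colon E\to N$.

It remains to compute the degree. Write $\Psi=(t_1,\dots,t_k,\Psi')$, with $\Psi'$ valued in $\Def_x^0\times N$. In the coordinates $(y_0,\zeta)$ of (c) we have $t_j=e^{c_j}\zeta_j$, for continuous functions $c_j$ permuted by $\Gamma$. Shrink the $c_j$ to zero, and shrink $\zeta$ to zero inside $\Psi'(y_0,\zeta)$. During this equivariant homotopy every zero has $\zeta=0$ and $\Psi'(y_0,0)=0$, so it equals $x$. The homotopy ends at $\mathrm{id}\times\Psi'|_{U_0}$.

Since $s(x)=0$, the map $\Psi'|_{U_0}$ is differentiable at $x$. Its derivative restricts to the isomorphism $\ker ds_x\to\Def_x^0$ of (d), and its $N$-component is $ds_x$. It is therefore invertible. It preserves orientation, by the definition of the orientation, and so does its restriction to each fixed subspace.
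\end{proof}

\begin{lemm}\label{branch}
If $U$ has degree one, so do the branches $U^\Lambda$ of Lemma \ref{good}.
\end{lemm}

\begin{proof}
Moving a stabilization into $N$, we may assume $W=\Ob_x$. Then $\alpha\Lambda\colon P\to W$ is onto, and $\alpha\Lambda v=\phi\circ r$ on $U^\Lambda$. Let $\beta'$ be a projection of $P$ onto $\ker(\alpha\Lambda)_x$. The degree of $(r,\beta'v)$ on $U^\Lambda$ is the degree of
$$(y,v)\longmapsto\bigl(r,\ \beta'v,\ \phi(r)-\alpha\Lambda v,\ \beta s-\beta\Lambda v\bigr)$$
on $U\times P$. Shrink $\phi(r)$ and $\beta\Lambda v$ to zero, and deform $\alpha\Lambda$ to its value at $x$. No new zero appears. The result is the product of $\Psi$ with an orientation preserving linear isomorphism.
\end{proof}

\section{The proof of the comparison theorem in homology}

We now define the analytic virtual class, and compare it with the class of any thickening whose branches have degree one. Let $M$ be an analytic stack with an atlas.

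In a chart, the normal cone $C\subset Z\times W$ of $Z$ in $R$ has pure dimension $\dim R$. It is invariant under translation by the image of $d\phi$ \cite[Lemma 3.2]{BF}. Let $p\colon\mathrm{Gr}\to M$ be the Grassmannian of locally free quotients of $\Ob$, of all ranks, and let $Q$ be the universal quotient. The map $p$ is proper.

Let $C'$ be a component of $C$, of multiplicity $m'$. Over a dense open part of its reduced support, $\Ob$ is locally free and $C'$ is the preimage of a cone $C''\subset\Ob$. If $C''$ is the zero section, let $G'\subset\mathrm{Gr}$ be the closure of the set of identity quotients $\Ob_x\to\Ob_x$ over this open part. Otherwise let $G'$ be the closure of the set of quotients of $\Ob_x$ by the lines in $C''_x$. In both cases $G'$ is an analytic set, and
\begin{equation}\label{bimero}
\ker(W\to Q)|_{G'}\longrightarrow C'\quad\text{is proper and bimeromorphic.}
\end{equation}
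The cycle $\sum m'[G']$ is compatible with restriction, stabilization and isomorphism of charts. By Lemma \ref{iso} these cycles glue to a cycle $[G]$ on $\mathrm{Gr}$. We define
\begin{equation}\label{an}
[M]\an=p_*\bigl(e(Q)\cap[G]\bigr)\in H_{2d}(M).
\end{equation}

Suppose $\Ob$ is a quotient of a holomorphic bundle $E_1$. By \eqref{bimero}, the kernel of $p^*E_1\to Q$ over $[G]$ pushes forward to the cone of \cite{LT1,BF} in $E_1$. Its intersection with the zero section is \eqref{an}. So for projective manifolds and orbifolds, $[M]\an$ is the homology class of the algebraic virtual cycle. In general $e(Q)$ is represented by a Chern form, so $[M]\an$ pairs nontrivially only with forms of type $(d,d)$.

Now let $(T,E,s)$ be a thickening whose branches have degree one. Let $\mathcal D$ be the closure of $\{(s(y)/\tau,\tau):\tau>0\}$ in $E\times[0,\infty)$, and let $C(s)\subset E|_M$ be its fibre over $0$. The boundary of $[T]\times(0,\infty)$ is a class $[C(s)]\in H_{2d+\rk E}(C(s))$. We fix its sign so that it is homologous to the graph of $s$.

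Each branch gives a continuous surjection $\rho_b\colon p^*E\to Q$. By $(*)$, the averages of the classes of their kernels over $[G]$ glue to a class $[\cN]$ on the union $\cN$ of these kernels.

\begin{prop}\label{cone}
We have $C(s)=p(\cN)$ and $[C(s)]=p_*[\cN]$.
\end{prop}

\begin{proof}
It suffices to prove both statements locally and for one branch. Indeed, the first then shows that $(*)$ applies to $C(s)$ in the degree $2d+\rk E$.

For a holomorphic chart, the graphs of $\phi/\tau$ with $\tau\in\CC$ form a flat family whose special fibre is $C$ \cite[Remark 5.1.1]{Fu}. So the limit class is the cycle $[C]$. For $\phi\oplus\mathrm{id}_N$ it is $[C]\times[N]$. In this case the assertion is \eqref{bimero}.

In general take $\Psi$ as in Definition \ref{one}. Choose a compact neighbourhood of $x$, and a small ball around $\Psi(x)$ that misses the image of its boundary. Over this ball $\Psi$ is proper of degree one, and hence onto. Together with $(\alpha,\beta)$, it maps $\mathcal D$ properly onto the corresponding space for $\phi\oplus\mathrm{id}_N$. The induced map of $E|_M$ is an isomorphism of bundles over the identity of $M$, compatible with the maps to $\Ob$. Proper push-forward commutes with the boundary map, so the assertion follows from the previous case.
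\end{proof}

For a section $\nu$ of $E$, let $\Th_\nu(E)$ be the Thom class translated to the graph of $\nu$.

\begin{lemm}\label{section}
Let $\nu$ be a continuous section of $E|_M$ such that the section $\bar\nu=\rho_b(\nu)$ of $Q$ does not depend on the branch. Then $\Th_\nu(E)\cap[\cN]=\bar\nu^*\Th(Q)\cap[G]$ in the homology of the zero set of $\bar\nu$.
\end{lemm}

\begin{proof}
By $(*)$, the averaged graphs of the $\rho_b$ over $[G]$ glue to a class $\Xi$ in $p^*E\oplus Q$. We have $\Th(Q)\cap\Xi=[\cN]$, and $\Th_\nu(E)\cap\Xi$ is the graph of $\bar\nu$. Both identities hold for each branch, and both are local by $(*)$. The two Thom classes commute, which gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{degree} and Lemma \ref{branch}, the thickenings that define $[M]\sym$ and $[IM]\sym$ have branches of degree one. For any such thickening, $\mathcal D$ meets the zero section over $[0,1]$ in $M\times[0,1]$. Proposition \ref{cone} and Lemma \ref{section} with $\nu=0$ now give
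\begin{equation}\label{main}
s^*\Th(E)\cap[T]=\Th(E)\cap[C(s)]=p_*\bigl(e(Q)\cap[G]\bigr)=[M]\an.
\end{equation}
The same computation applies to $IM$.
\end{proof}

We next define the two classes in Theorem \ref{C}. The map $u^*T_X\to\omega_C$ given by $\xi\mapsto\theta(\xi,du)$ induces a cosection $\sigma\colon\Ob\to\cO_M$, which vanishes exactly on $M_\theta$ \cite[\S6]{KL}.

The cosection vanishes on the cone. To see this, lift it to a holomorphic $\tilde\sigma\colon R\to W^\vee$, so that $\tilde\sigma\, d\phi\equiv0$ modulo $I$. A nonzero $v\in C_x$ is proportional to the leading coefficient of $\phi$ along some arc through $x$. If $\phi$ has order $e$ along the arc, then $\tilde\sigma\,d\phi$ has order at least $e$. Its coefficient of order $e-1$ is a nonzero multiple of $\sigma(v)$, so $\sigma(v)=0$.

Thus $\sigma$ is a section of $Q^\vee$ on the support of $[G]$. The localized analytic class is
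\begin{equation}\label{loc}
p_*\bigl((-1)^{\rk Q}\sigma^*\Th(Q^\vee)\cap[G]\bigr)\in H_{2d}(M_\theta).
\end{equation}
In the algebraic case this is the class of \cite{KL}. Indeed, on a component of $[G]$ where $\sigma=0$, both use $e(Q)$. On any other component, blow up so that $\sigma$ maps $Q$ onto $\cO(-D)$, with kernel $Q'$. Then both give $-D\cdot e(Q')$.

On the symplectic side, define $K$ by $\langle\xi,K\eta\rangle=\operatorname{Re}\theta(\xi,\eta)$. It is skew and anticommutes with $J$. For $\epsilon\in\CC$ put $J_\epsilon=(1+J\epsilon K)^{-1}J(1+J\epsilon K)$, as in \cite{Le,LP}. Then
$$(1+J\epsilon K)\,\dbar_{J_\epsilon}u=\dbar u-\epsilon KJ\partial u.$$
For a $J_\epsilon$-holomorphic map, the integral of $u^*\operatorname{Re}(\bar\epsilon\theta)$ is a positive multiple of $\int|\dbar u|^2$. It vanishes because $\theta(A)=0$. So for $\epsilon\ne0$ the moduli space is $M_\theta$.

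\begin{proof}[Proof of Theorem \ref{C}]
Carry out the symplectic construction for the family $J_\epsilon$ near $M_\theta\times\{0\}$, with forms that vanish near nodes and markings. We obtain $(T,E,s)$ and a map $\epsilon\colon T\to\CC$ whose fibres define the virtual classes of the $J_\epsilon$.

Regard $\epsilon$ as one more component of the section. Each chart, with the bundle $E'=E\oplus\CC$ and the section $s'=(s,\epsilon)$, is then a Cauchy--Riemann chart for $J$. The section $\nu=(0,1)$ is sent to the form $KJ\partial u$. This form satisfies (b), by the exponential decay of pseudo-holomorphic cylinders of small energy \cite[\S4.7]{MS}. So Proposition \ref{cone} applies to $(T,E',s')$.

Since $\theta(KJ\xi,\xi)=-i|K\xi|^2$, we have
\begin{equation}\label{positive}
\sigma(\rho(\nu))=c\int|K\,du|^2
\end{equation}
for a constant $c\ne0$. As $\sigma$ vanishes on the cone, the graph of $\nu$ meets $C(s')$ only over $M_\theta$. For $\tau>0$ it meets the graph of $s'/\tau$ in the moduli space of $J_\tau$, which is $M_\theta$. Capping $\mathcal D$ with $\Th_\nu(E')$ therefore shows that the virtual class of $J_\tau$ is $\Th_\nu(E')\cap[C(s')]$ in $H_{2d}(M_\theta)$.

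By Lemma \ref{section}, this class is $p_*(\bar\nu^*\Th(Q)\cap[G])$. By \eqref{positive}, the linear homotopy from $\bar\nu/c$ to the metric dual of $\sigma$ has no zeros outside $p^{-1}(M_\theta)$. The metric identifies $Q$ with the conjugate of $Q^\vee$, which changes the orientation by $(-1)^{\rk Q}$. We obtain \eqref{loc}.
\end{proof}

\section{The proof of the comparison theorem in $K$-theory}

This section proves an index theorem for $\cO\vir$ and deduces Theorem \ref{B} from it. Let $M$ be a compact analytic stack with an atlas. After stabilizing, we use only charts of one fixed dimension, on which $\phi$ is nowhere identically zero. By Lemma \ref{iso} they are locally isomorphic. An \emph{automorphism} of a chart will mean a germ of an isomorphism that lies over the identity of $Z\to M$. It has the form
\begin{equation}\label{auto}
\Phi=\mathrm{id}+L\phi,\qquad a\equiv1+d\phi\,L'\pmod I,
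\end{equation}
with $L$ and $L'$ holomorphic.

A \emph{system} assigns to each chart a coherent sheaf on $Z$, compatibly with restrictions and isomorphisms. A system on which the automorphisms act trivially is a coherent sheaf on $M$. Call a system \emph{unipotent} if it has a finite filtration with quotients of this kind. Subquotients and extensions of unipotent systems are unipotent. By the Schreier refinement theorem, a unipotent system has a well-defined class in the Grothendieck group of coherent sheaves on $M$, and this class is additive.

Let $\cK=\Lambda^\bullet W^\vee\otimes\cO_R$ be the Koszul complex of $\phi$. Filter it by the subcomplexes with terms $\Lambda^iW^\vee\otimes I^{j-i}$. Then $\gr\cK=\Lambda^\bullet W^\vee\otimes\cO_C$ is the Koszul complex of the tautological section on the cone. The gluing of its homology is due to Kiem and Savvas \cite{KS}.

\begin{lemm}
The systems $H_i(\gr\cK)$ are sheaves on $M$. The systems $H_i(\cK)$ are unipotent, and
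$$\cO\vir:=\sum(-1)^i[H_i(\gr\cK)]=\sum(-1)^i[H_i(\cK)].$$
\end{lemm}

\begin{proof}
By translation invariance of $C$, the maps $1+c\,d\phi\,L'$ for $c\in\CC$ define endomorphisms $f_c$ of the differential algebra $\gr\cK$. The automorphism \eqref{auto} acts by $f_1$. Let $\partial_j$ be the derivation of $\cO_C$ given by translation along $\partial\phi/\partial x_j$, and let $L'_j\in W^\vee\otimes\cO_Z$ be the components of $L'$. Let $h_c$ be the odd $f_c$-derivation which kills $\Lambda^1W^\vee$ and sends $g\in\cO_C$ to $\sum_jL'_j\,f_c(\partial_jg)$. Checking on generators, $df_c/dc$ is the commutator of $h_c$ with the differential. So $f_1$ is homotopic to the identity.

The spectral sequence of the filtration is functorial, and it converges by the Artin--Rees lemma. This gives the other two assertions.
\end{proof}

In the algebraic case the $H_i(\gr\cK)$ are the Tor sheaves of the cone with the zero section. So $\cO\vir$ is then the virtual structure sheaf of \cite{YL}.

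We now introduce the smooth objects on which the index is taken. Write $(\phi)$ for the ideal generated by the components of $\phi$ in the smooth complex valued functions.

\begin{defi}
A smooth model of $M$ is a smooth orbifold $T$ with a complex vector bundle $E$ and a smooth section $s$ with zero set $M$, covered by identifications with holomorphic charts. Each transition $(\psi,a)$ between two of these must satisfy two conditions. The diffeomorphism $\psi$ is congruent modulo $(\phi)$ to a holomorphic extension of the transition $Z\to Z'$. The bundle map $a$ induces the identity on the fibres of $\Ob$.
\end{defi}

\begin{lemm}\label{model}
If $M$ has an equivariant chart at each point, it has a smooth model covered by equivariant charts.
\end{lemm}

\begin{proof}
Call a function on $M$ smooth if it locally extends to a smooth function on a chart. Using \cite{Pa} and cut-off functions, choose a smooth complex bundle $E$ on $M$ with a smooth surjection to $\Ob$. Locally it lifts to maps $E\to W$, and two lifts differ by $d\phi\,L$ with $L$ smooth. Near $x$, take an equivariant chart with $W=\Ob_x$ and stabilize it by $\ker(E_x\to\Ob_x)$. The lift can then be taken to be an isomorphism $E|_Z\cong W$.

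We glue finitely many such charts one at a time, keeping their identifications with $E$. Suppose $T$ has been built near a compact set $K\subset M$, and let $[R'/\Gamma]$ be a chart near a compact set $K'$, with a linear action. Near $K\cap K'$, the cover $Z'\to M$ extends to a $\Gamma$-cover $T'$ of an open set of $T$. We need an equivariant transition $(\psi,a)$ from $T'$ to $R'$ with $a|_M=\mathrm{id}_E$.

Such pairs $(\psi_j,a_j)$ exist locally, if we ignore invertibility for the moment. Indeed, apply \eqref{modify} to a holomorphic morphism, with a smooth $L$ chosen to make $a|_M=\mathrm{id}_E$. Put $\psi=\sum\chi_j\psi_j$, where $\chi_j$ is a partition of unity and the collection $(\chi_j,\psi_j)$ is $\Gamma$-invariant. All the $\psi_j$ are congruent modulo $(\phi)$, and $\phi'$ is holomorphic. Hence
$$\phi'\circ\psi\equiv\sum\chi_j\,\phi'\circ\psi_j=\Bigl(\sum\chi_ja_j\Bigr)\phi\pmod{(\phi)^2}.$$
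So the conditions $a\phi=\phi'\circ\psi$ and $a|_M=\mathrm{id}_E$ can be solved locally. They are affine in $a$, so they can be solved globally and equivariantly.

Along $M$ we have $d\phi'\,d\psi=a\,d\phi$, and $d\psi$ is the identity on $\ker d\phi$. So $d\psi$ is injective, hence invertible, and $\psi$ is a diffeomorphism near $K\cap K'$. After shrinking both pieces, we glue along it.
\end{proof}

Along $M$, the transitions of a smooth model have complex linear derivatives $d\Phi+L\,d\phi$. So $T$ is almost complex near $M$. The Koszul complex of $s$ is a compactly supported class in the orbifold $K$-theory of $T$. Extend $V$ to a neighbourhood of $M$, and let $\ind(T,V)$ be the index of the Dolbeault symbol twisted by this class and by $V$.

\begin{theo}\label{index}
For any smooth model $T$ of $M$ and any holomorphic vector bundle $V$ on $M$,
$$\chi(M,\cO\vir\otimes V)=\ind(T,V).$$
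\end{theo}

The proof uses weighted principalization, in the following form \cite{ATW,McQ}. At each of its zeros, a nonzero ideal $I$ on a manifold $R$ has an invariant $(a_1\le\dots\le a_m)$, with rational $a_i\ge1$. It is upper semicontinuous for a lexicographic order, and for fixed $\dim R$ its values form a well-ordered set. The number of $a_i$ equal to $1$ is the rank of $d\phi$. The locus $Y$ where the invariant is maximal is smooth. Write $a_i=\ell/w_i$ there, where the $w_i$ are positive integers without a common factor. Locally $Y=\{x_1=\dots=x_m=0\}$, and giving $x_i$ the weight $w_i$ defines a filtration of $\cO_R$ that depends only on $I$. Every element of $I$ has weight at least $\ell$. On the weighted blow-up, with exceptional divisor $D$, the ideal $I\cdot\cO(\ell D)$ has a strictly smaller maximal invariant. These statements are local and canonical, and they hold for excellent rings of characteristic zero \cite{McQ}. They therefore apply to complex manifolds, through the rings of holomorphic germs along closed polydiscs.

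As our charts are locally isomorphic, the invariant is a function on $M$. Its maximal locus $Y\subset M$ is a compact complex orbifold. Complete $x_1,\dots,x_m$ to coordinates, and put $w_i=0$ for $i>m$. Set
$$x_i=\tau^{w_i}\hat x_i,\qquad\hat\phi(\tau,\hat x)=\tau^{-\ell}\phi(x).$$
The weighted blow-up $\pi\colon\tilde R\to R$ is the quotient of $\{(\hat x_1,\dots,\hat x_m)\ne0\}$ by $\CC^*$, acting with weight $-1$ on $\tau$ and weight $w_i$ on $\hat x_i$. On it $\hat\phi$ is a section of $W(-\ell D)$.

\begin{lemm}\label{blow}
The charts $(\tilde R,W(-\ell D),\hat\phi)$ define a compact stack $\pi\colon\tilde M\to M$ with an atlas. A smooth model $T$ of $M$ gives a smooth model $\tilde T$ of $\tilde M$.
\end{lemm}

\begin{proof}
Isomorphisms of charts preserve the filtration, so they lift. The map $\mathrm{id}+L\phi$ lifts to
\begin{equation}\label{lift}
\hat x_i\longmapsto\hat x_i+\tau^{\ell-w_i}L_i\hat\phi,
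\end{equation}
where $\ell\ge w_i$. This is the identity on the zero space of $\hat\phi$, so these zero spaces glue to $\tilde M$. Moreover $\partial\phi/\partial x_i=\tau^{\ell-w_i}\,\partial\hat\phi/\partial\hat x_i$. Hence $\coker d\hat\phi$ is a quotient of $\pi^*\Ob(-\ell D)$, and these sheaves glue as well. Formula \eqref{lift} with smooth $L$ shows that the transitions of $T$ lift to transitions of the required kind.
\end{proof}

Let $N_w$ be the part of weight $w$ of the graded normal bundle of $Y$ in $R$. Along $Y$, the derivative $d\phi$ involves only the variables of weight $\ell$, and its rank is their number. So $d\phi$ embeds $N_\ell$ in $W$, and the quotient $\Ob_Y=\Ob|_Y$ is locally free. By \eqref{lift}, the bundles $N'=\bigoplus_{w<\ell}N_w$ glue to a holomorphic bundle on $Y$. Define the virtual holomorphic bundle
$$\Omega=(-1)^{\rk N'}\sum_i(-1)^i\,\Lambda^i\Ob_Y^\vee\otimes\bigl(\Sym N'\otimes\det N'\bigr)_{\le i\ell},$$
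where the subscript selects the part of total weight at most $i\ell$.

\begin{lemm}\label{wall1}
In the Grothendieck group of $M$ we have $\cO\vir_M-\pi_*\cO\vir_{\tilde M}=\Omega$.
\end{lemm}

\begin{proof}
The Koszul complex $\tilde\cK$ of $\hat\phi$ has terms $\Lambda^iW^\vee(i\ell D)$. Its homology is canonically filtered by sheaves on $\tilde M$. So the cohomology of $R\pi_*\tilde\cK$ is unipotent, with alternating sum $\pi_*\cO\vir_{\tilde M}$.

For $e\ge0$, the cone of $\cO_R\to R\pi_*\cO(eD)$ is a single sheaf $\mathcal H_e$ in degree $m-1$. It is the part of weight $-e$ of the local cohomology along $\hat x_1=\dots=\hat x_m=0$. Over $\cO_Y$ it has the basis
$$\tau^j\hat x_1^{-b_1}\cdots\hat x_m^{-b_m},\qquad j\ge0,\quad b_1,\dots,b_m\ge1,\quad j+b_1w_1+\dots+b_mw_m=e.$$
The cone of $\cK\to R\pi_*\tilde\cK$ is therefore the complex with terms $\Lambda^iW^\vee\otimes\mathcal H_{i\ell}$, shifted by $m-1$.

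Filter this complex first by the power $j$ of $\tau$, and then by $i-(b_1+\dots+b_m)$. Both filtrations are finite and are preserved by isomorphisms of charts. The graded complex has terms
$$\Lambda^iW^\vee\otimes(\Sym N\otimes\det N)_{\le i\ell},\qquad N=N'\oplus N_\ell,$$
and its differential is induced by $N_\ell\subset W$. The factor $\Lambda^\bullet N_\ell^\vee\otimes\Sym N_\ell\otimes\det N_\ell$ has homology only in degree $\rk N_\ell$, where it is the trivial line $\det N_\ell^\vee\otimes\det N_\ell$. So the homology of the graded complex consists of the bundles appearing in $\Omega$, shifted by $\rk N_\ell$. Automorphisms act trivially on them. Hence the cone has unipotent cohomology, with alternating sum $-\Omega$. The long exact sequence completes the proof.
\end{proof}

\begin{lemm}\label{wall2}
We have $\ind(T,V)-\ind(\tilde T,\pi^*V)=\chi(Y,\Omega\otimes V)$.
\end{lemm}

\begin{proof}
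Let $\mathcal P$ be the weighted blow-up of $T\times\mathbb P^1$ along $Y\times\{0\}$, where the coordinate $z=\tau\hat z$ of $\mathbb P^1$ has weight one. By \eqref{lift} it is a smooth orbifold. It carries the section $\hat\phi$, whose zero set is compact, and it is almost complex near this set.

Let the circle act by rotating $z$, and let $q$ be the character of the function $z$. The fixed loci are $T\times\{\infty\}$, the locus $\tilde T=\{\hat z=0\}$, and the copy $\{\tau=\hat x_1=\dots=\hat x_m=0\}$ of $Y$. Their conormal bundles are $q^{-1}$, $q\,\cO(D)$ and $q\oplus\bigoplus_wq^{-w}N_w^\vee$. The components of $\hat\phi$ have character $1$ on the first two and $q^{-\ell}$ on the third, where $E\cong N_\ell\oplus\Ob_Y$. By the localization theorem for orbifold indices \cite{Ve,Me}, the equivariant index of $\mathcal P$ is
$$\frac{\ind(T,V)}{1-q^{-1}}+\ind\Bigl(\tilde T,\frac{\pi^*V}{1-q\,\cO(D)}\Bigr)+\chi\Bigl(Y,\frac{V\otimes\lambda_{-1}(q^{-\ell}\Ob_Y^\vee)}{(1-q)\prod_{w<\ell}\lambda_{-1}(q^{-w}N_w^\vee)}\Bigr).$$
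Here $\lambda_{-1}=\sum(-1)^i\Lambda^i$. On the compact complex orbifold $Y$, the index of a holomorphic bundle is its Euler characteristic \cite{Ka1}.

The sum is a Laurent polynomial in $q$, so its expansions at $q=\infty$ and at $q=0$ have the same constant term. At $\infty$ the three terms contribute $\ind(T,V)$, $0$ and $0$. At $0$ we have
$$\lambda_{-1}(q^{-w}N_w^\vee)^{-1}=(-1)^{\rk N_w}\det(q^wN_w)\otimes\Sym(q^wN_w),$$
and the three terms contribute $0$, $\ind(\tilde T,\pi^*V)$ and $\chi(Y,\Omega\otimes V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
By Lemmas \ref{blow}--\ref{wall2}, the difference of the two sides is unchanged when $(M,T,V)$ is replaced by $(\tilde M,\tilde T,\pi^*V)$. This step keeps the dimension of the charts and lowers the maximal invariant. After finitely many steps $M$ is empty, and both sides are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
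Take the smooth model $T$ given by Proposition \ref{atlas} and Lemma \ref{model}. We first show that $[TT]-[E]=\mathfrak t$ on $M$. Choose a global complex of topological bundles representing $\TT$. Locally the complex $ds\colon TT|_M\to E|_M$ is $d\phi$. So it has local chain maps to the global complex which induce the canonical identifications of $T_xM$ and $\Ob_x$ at every point. Patching these by a partition of unity gives a global chain map with the same property. Its cone is an exact complex of bundles, which proves the claim.

By Theorem \ref{index} and Kawasaki's formula \cite{Ka2},
$$\chi(M,\cO\vir\otimes V)=\int_{s^*\Th(E^\gamma)\cap[IT]}\operatorname{Ch}(V)\operatorname{Td}(\mathfrak t).$$
Now $(IT,E^\gamma,s)$ is a thickening of $IM$ which is locally a holomorphic chart, so it has degree one. By \eqref{main}, the cycle of integration is $[IM]\an$. By Theorem \ref{A}, this is $[IM]\sym$. The right side is therefore \eqref{chisym}.
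\end{proof}

\end{document}
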